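\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\WR}{\mathrm{WRank}^{\oplus}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\A}{\bm{A}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\done}{\mathrm{done}}
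\newcommand{\one}[1]{\mathbf{1}\{#1\}}

\title{The Weak Rank Principle is hard for bounded-depth Frege\\ and bounded-depth sum-of-squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the size of proofs of the Weak Rank Principle over $\bF_2$, which says that an $n\times n$ matrix $\A$ of rank greater than $r$ has no factorization $\sX\sY^\top$ with $r$ columns.
We allow sum-of-squares (SoS) and polynomial calculus proofs to introduce new variables for arbitrary circuits of constant depth $d$.
We show that such proofs need size $\exp\exp((\log r)^{\Omega(1/d)})$, for every $n$ and every $\A$.
The same bound follows for depth-$d$ Frege.
It exceeds every quasipolynomial in $r$, so it separates the Weak Rank Principle from the Weak Pigeonhole Principle, which has bounded-depth Frege proofs of quasipolynomial size.
The proof is a reduction of the principle to itself that turns a short bounded-depth proof into an ordinary proof of low degree.
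It combines secret sharing with a new switching lemma.
We derive corresponding lower bounds for the Oddtown Principle with any number of sets, for matrix rigidity, and for tensor rank.
\end{abstract}

\tableofcontents

\section{Introduction}

The product of an $n\times r$ matrix and an $r\times n$ matrix has rank at most $r$.
When $n$ is allowed to be much larger than $r$, this fact is called the \emph{Weak Rank Principle}.
It is the linear-algebraic counterpart of the Weak Pigeonhole Principle, and a proof system that cannot derive it is also unable to derive many lower bounds in algebraic complexity.

Kunisky and Yu~\cite{KY26} recently showed that its real version has sum-of-squares (SoS) degree exactly $2r+2$.
They also observed that, for the identity matrix, the degree drops to a constant once the entries are required to be Boolean.
The propositional version, in which arithmetic is modulo $2$, therefore needs other methods.
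For that version, Garl\'ik, Gryaznov, Ren, and Tzameret~\cite{GGRT26} proved size lower bounds in polynomial calculus over $\bF_2$ and in Sherali--Adams.

All of these results concern proofs that mention only the variables of the encoding.
Much can change when a proof may make definitions.
The pigeonhole principle with $2r$ pigeons and $r$ holes is exponentially hard for resolution, yet it has proofs of quasipolynomial size once constant-depth definitions are allowed, that is, in bounded-depth Frege~\cite{PWW88,MPW02}.

Our main result is that rank has no such shortcut, even when constant-depth definitions are combined with SoS reasoning or with polynomial calculus over any field (Theorem~\ref{thm:main}).
The bound holds for every target matrix and does not weaken as $n$ grows.
It follows from a general theorem that converts size into degree for this principle (Theorem~\ref{thm:lift}).

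\subsection{Proof Systems with Bounded-Depth Definitions}

\begin{definition}[Extension]
An \emph{extension} of a CNF $\calF$ introduces new variables one at a time.
Each has a definition $e:=l_1\vee\dots\vee l_s$, where the $l_i$ are literals of earlier variables.
The definition contributes the clauses $\bar e\vee l_1\vee\dots\vee l_s$ and $\bar l_i\vee e$ for $i\in[s]$.
The variables of $\calF$ have depth $0$, and the depth of $e$ is one more than the largest depth of an $l_i$ (it is $1$ if $s=0$).
\end{definition}

We translate clauses to polynomials using one indeterminate for each literal.
The \emph{polynomial axioms} are $l^2-l$ and $l+\bar l-1$ for each literal $l$, and $\prod_{l\in C}\bar l$ for each clause $C$.

\begin{definition}[Depth-$d$ Refutations]
Choose any extension of $\calF$ whose variables have depth at most $d$, and let $f_1,f_2,\dots$ be the polynomial axioms of the extended CNF.
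A \emph{depth-$d$ SoS refutation} of $\calF$ is an identity of real polynomials
\[
-1=\sum_j q_j^2+\sum_i g_if_i .
\]
A \emph{depth-$d$ polynomial calculus (PC) refutation} over a field $\bF$ derives $1$ from the $f_i$ by taking linear combinations and multiplying by literals.
The \emph{size} is the number of monomials and occurrences of literals in the definitions and in the refutation, including the axioms it uses.
Coefficients are free.
\end{definition}

For $d=0$ these are ordinary SoS and PC with variables for negations, and degree has its usual meaning.

\begin{remark}[Bounded-Depth Frege]\label{rem:frege}
Depth-$d$ PC polynomially simulates depth-$d$ Frege, by the following standard translation.
Name each subformula by a literal, merging nested disjunctions and treating conjunctions by De Morgan's laws.
Each inference then has a short resolution derivation from the extension clauses, and PC simulates resolution~\cite{ABRW02}.
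The new systems can also be much stronger than bounded-depth Frege.
For example, the pigeonhole principle with $r+1$ pigeons has constant SoS degree (see~\cite{KY26}), but is exponentially hard for bounded-depth Frege~\cite{KPW95,PBI93}.
\end{remark}

\subsection{The Weak Rank Principle over $\bF_2$}

We compute each inner product through its partial sums, as in the bamboo-tree encoding of~\cite{GGRT26}.

\begin{definition}[Weak Rank Principle]
Let $\A\in\bF_2^{n\times n}$.
The formula $\WR_r(\A)$ has Boolean variables $\sX_{i,p}$, $\sY_{j,p}$ for $p\in[r]$ and $\sZ_{i,j,p}$ for $0\le p\le r$, where $i,j\in[n]$.
Its \emph{axioms} are the following equations over $\bF_2$, each written as a set of clauses:
\[
\sZ_{i,j,0}=0,\qquad
\sZ_{i,j,p}=\sZ_{i,j,p-1}+\sX_{i,p}\sY_{j,p},\qquad
\sZ_{i,j,r}=\A_{i,j}.
\]
We call $p$ the \emph{column} of the variables $\sX_{i,p},\sY_{j,p},\sZ_{i,j,p}$.
\end{definition}

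The formula is unsatisfiable exactly when $\A$ has rank greater than $r$.
The next notion lets us change the encoding, for instance by adding variables for the products, and pass to other principles.

\begin{definition}[Local Reduction]
A CNF $\calF$ of width at most $c$ is \emph{$c$-reducible} to $\WR_r(\A)$ if each of its variables can be replaced by a Boolean function of at most $c$ variables of $\WR_r(\A)$, in such a way that each clause becomes a consequence of at most $c$ axioms.
\end{definition}

\subsection{Related Work}

Bonet, Buss, and Pitassi~\cite{BBP95} discussed statements of linear algebra as candidate hard instances for Frege systems.
Soltys and Urquhart~\cite{SU04} obtained bounded-depth Frege lower bounds for matrix identities by a reduction from the pigeonhole principle.
Galesi, Grochow, Pitassi, and She~\cite{GGPS23} used this reduction to bound the PC degree of the rank principle.
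For bounded-depth Frege, the reduction gives an exponential bound when $n=r+1$.
For $n\ge2r$ it cannot give more than a quasipolynomial bound, and we know of no published superpolynomial bound in that range.

The bounds of~\cite{GGRT26} hold for every $\A$, so they make matrix multiplication a \emph{proof complexity generator} in the sense of~\cite{ABRW04}.
Tensor rank is treated in~\cite{GGLST26}.
For bounded-depth Frege, Khaniki~\cite{Kha22} proved the hardness of Nisan--Wigderson generators whose base function is given by nondeterministic witnesses.
Ren, Wang, and Zhong~\cite{RWZ25} construct generators for strong systems under cryptographic assumptions.
Our results are unconditional, and every auxiliary variable in our encoding is determined by $\sX$ and $\sY$.

We use several known ideas.
Representing formulas by shallow decision trees goes back to~\cite{Ajt94,KPW95,PBI93}, and passing from these trees to low-degree identities goes back to~\cite{BIKPP96}.
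H{\aa}stad~\cite{Has21} used random projections of a formula onto a smaller copy of itself, and~\cite{GGRT26} applied generalized restrictions to the rank principle.
Our switching lemma builds on Razborov's encoding proof~\cite{Raz95} of H{\aa}stad's lemma~\cite{Has86}, in the form given by Kelley~\cite{Kel21}.
It is derandomized as in Trevisan and Xue~\cite{TX13}.
Using secret sharing against an observer who reads few wires is the idea behind the private circuits of Ishai, Sahai, and Wagner~\cite{ISW03}.

\section{Main Results}

\subsection{Complexity of the Weak Rank Principle}

\begin{theorem}\label{thm:main}
Fix integers $c\ge4$ and $d\ge0$.
There is $\varepsilon>0$ such that the following holds for all sufficiently large $r$, all $n$, and all $\A\in\bF_2^{n\times n}$.
Every refutation of $\WR_r(\A)$ in depth-$d$ SoS, in depth-$d$ PC over any field, or in depth-$d$ Frege has size at least
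\[
S_d(r):=2^{2^{\varepsilon(\log r)^{1/(2d+3)}}}.
\]
The same bound holds for every CNF that is $c$-reducible to $\WR_r(\A)$.
\end{theorem}

The function $S_d(r)$ eventually exceeds $2^{(\log r)^C}$ for every constant $C$.
Taking $r=\lceil n^{\delta}\rceil$ for any fixed $\delta\in(0,1)$, the map $(\sX,\sY)\mapsto\sX\sY^\top$ stretches $O(n^{1+\delta})$ bits to $n^2$ bits.
None of these systems has a proof of quasipolynomial size that any given matrix is outside its range.

Our bound is not exponential, and we do not know whether $\exp(r^{\Omega_d(1)})$ is the truth for all $n$.
For $d=0$ and PC over $\bF_2$, the exponential bound of~\cite{GGRT26} is stronger.

\subsection{From Size to Degree}

General size--degree tradeoffs say nothing about $\WR_r(\A)$ when $n$ is large, since the formula has too many variables.
The next theorem takes their place and also removes the definitions.

\begin{theorem}\label{thm:lift}
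Fix $c\ge4$ and $d\ge0$.
There is a constant $C$ with the following property.
Let $t\ge C$ and $1\le\eta\le\sqrt t$ be integers, and suppose that $\log r\ge C\eta(\log t)^{2d+2}$.
Let $\calF$ be $c$-reducible to $\WR_r(\A)$.
If $\calF$ has a depth-$d$ SoS refutation of size at most $2^{t/3}$, then $\WR_{2^\eta}(\A')$ has an ordinary SoS refutation of degree at most $Ct^{d+1}$, for some principal submatrix $\A'$ of $\A$ of order at most $2^t$.
The same holds for PC over any field.
\end{theorem}

We combine it with two degree lower bounds, both obtained by standard methods.

\begin{proposition}\label{prop:degree}
Let $\Delta$ be a sufficiently large integer, let $n\le 2^t$, and suppose that $r\ge(\Delta+1)(3\Delta t)^2$.
For every $\A\in\bF_2^{n\times n}$, the formula $\WR_r(\A)$ has no degree-$\Delta$ refutation in SoS or in PC over any field.
\end{proposition}

\subsection{Applications}

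In these corollaries, a refutation may be in any of the depth-$d$ systems of Theorem~\ref{thm:main}, we take $c$ to be a large enough constant, and $r$ is sufficiently large.

\subsubsection{The Oddtown Principle}

The Oddtown Principle says that a ground set of size $R$ cannot contain $n>R$ odd sets with pairwise even intersections.
We encode it by identifying $\sY$ with $\sX$ in $\WR_R(\bm I_n)$.
Its real analogue has SoS degree $4$~\cite{KY26}.
Over $\bF_2$, our lower bound survives the identification.

\begin{corollary}\label{cor:odd}
For every $n$ and every $R\ge3r+1$, refuting the Oddtown formula requires size $S_d(r)$.
\end{corollary}

\subsubsection{Matrix Rigidity}

To express that $\A$ is close to a matrix of rank $r$, change the last axiom to $\sZ_{i,j,r}+\mathsf E_{i,j}=\A_{i,j}$.
Then add any constant-width CNF, in $\mathsf E$ and fresh variables, that encodes an upper bound on the number of nonzero entries of $\mathsf E$.

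\begin{corollary}\label{cor:rigid}
For every matrix $\A$ and every sparsity bound, refuting this formula requires size $S_d(r)$.
\end{corollary}

\subsubsection{Tensor Rank}

For $\bm T\in\bF_2^{n\times n\times n}$, encode the equations $\sum_{p\le R}\mathsf U_{i,p}\mathsf V_{j,p}\mathsf W_{\ell,p}=\bm T_{i,j,\ell}$ by partial sums.

\begin{corollary}\label{cor:tensor}
For every $\bm T$ and every $R\ge nr$, refuting this formula requires size $S_d(r)$.
In particular, for fixed $\delta>0$, no family of tensors has proofs of quasipolynomial size that its rank exceeds $n^{1+\delta}$.
\end{corollary}

\subsection{Proof Overview of Theorem~\ref{thm:lift}}

We remove one layer of definitions at a time.
Each round substitutes an \emph{inner} instance with fewer columns into the current \emph{outer} instance, so that given narrow DNFs become shallow decision trees.
The matrix $\A$ stays the same.
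This is unavoidable in general: a random $\A$ is far from every matrix of small rank, so no restriction can satisfy most equations and discard them.

Arrange each inner sum as a binary tree.
In the outer sum, give each node $D$ possible positions below its parent, and choose one of them pseudorandomly for each equation.
Extra columns add masks to all partial sums.
A variable of the outer instance then rarely depends on the inner variables, and its value does not reveal whether it does.

The difficulty is that the positions and masks must be computed by the outer matrices, which a DNF can read.
We split the coefficients that describe them into $k+1$ additive shares, stored in columns of $k+1$ colors.
A term of width $k$ misses some color.
The terms that miss a given color can be rewritten, using a few inner axioms, as tests that are independent of the positions and masks.
Our switching lemma applies to each of these $k+1$ families of tests.

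After $d+1$ rounds, every monomial of the refutation has become a shallow decision tree, and hence a polynomial of low degree.

\section{Notations}\label{sec:notation}

Logarithms are to base $2$, and Boolean quantities are added in $\bF_2$ in Sections~\ref{sec:switch} and~\ref{sec:step}.
We identify a branch of a decision tree with the conjunction of its answers, and call it a $0$-branch or a $1$-branch according to its output.
A condition on the variables of a rank formula is \emph{$k$-refutable} if there is a set of at most $k$ axioms such that no assignment satisfies both the condition and those axioms.

Random bits are \emph{$K$-wise independent} if any $K$ or fewer of them are jointly uniform.
Given $K$ and $n\le2^t$, identify $[n]$ with a subset of $\bF_{2^t}$ and put
\begin{equation}\label{eq:phi}
\varphi(i):=(1,i,\dots,i^{K-1})\in\bF_{2^t}^K\cong\bF_2^{tK}.
\end{equation}
By the Vandermonde determinant, any $K$ of these vectors are linearly independent over $\bF_2$.
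The same then holds for the vectors $\varphi(i)\otimes\varphi(j)$.
Thus a uniformly random linear form takes $K$-wise independent values on either family.

\section{A Switching Lemma for Masked Systems}\label{sec:switch}

\subsection{Masked Systems}

\begin{definition}[Masked System]
Let $D$ be a power of two.
A \emph{masked system} has a finite set of \emph{units} and a finite set of \emph{cells}.
Each unit $U$ has a set $N(U)$ of at most two units, called its \emph{neighbors}; this relation need not be symmetric.
Certain disjoint sets of cells are called \emph{blocks}.
Each block $B$ has an \emph{owner} unit $U(B)$ and a \emph{label} in $[D]$.

A choice of \emph{positions} $h(U)\in[D]$ for all units determines which blocks are \emph{live}.
Each unit $U$ owns at most one live block, and the label of that block is $h(U)$.
Given a \emph{mask} $\mu\in\bF_2^{\mathrm{cells}}$ and a \emph{value} $\xi_U\in\{0,1\}^2$ for each unit, the \emph{contents} of the cells are
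\begin{equation}\label{eq:contents}
m(\xi)=\mu+\Phi_0(h)+\sum_{B\text{ live}}\Phi_B\big(\xi_{U(B)},\,h|_{N(U(B))}\big).
\end{equation}
Here $\Phi_0$ and the $\Phi_B$ are fixed functions with values in $\bF_2^{\mathrm{cells}}$, and $\Phi_B$ is supported on $B$.
\end{definition}

A \emph{test} is a Boolean function of the contents of a specified set of cells.
It \emph{reads} the blocks that meet this set.
We regard $(h,\mu)$ as a string of bits.
A test is \emph{$(w,s)$-local} if it reads at most $w$ blocks, and some fixed set of at most $s$ bits of $(h,\mu)$ determines both which of those blocks are live and the outcome of the test as a function of $\xi$.

\begin{definition}[Canonical Tree]
Fix $(h,\mu)$ and an ordered list of tests.
The \emph{canonical tree} queries values of units.
Given the answers $\pi$ so far, call a test \emph{possible} if it holds at $m(\xi)$ for some $\xi$ extending $\pi$.
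If no test is possible, output $0$.
Otherwise take the first possible test, and let $Q$ be the set of unqueried owners of the live blocks it reads.
If $Q$ is empty, output $1$.
If not, query all units in $Q$, which we call one \emph{step}, and repeat.
\end{definition}

At a $0$-leaf, all tests fail for every $\xi$ extending the answers.
At a $1$-leaf, one particular test holds for every such $\xi$.

\subsection{Depth of the Canonical Tree}

We use the following theorem.

\begin{theorem}[Bazzi~\cite{Baz09}]\label{thm:bazzi}
For a CNF with $M$ clauses and $0<\delta\le1/2$, there is $K=O(\log^2(M/\delta))$ such that its acceptance probability under any $K$-wise independent distribution is within $\delta$ of its acceptance probability under the uniform distribution.
\end{theorem}

\begin{lemma}\label{lem:switch}
There is an absolute constant $C_0$ with the following property.
Let $w,s,\tau,M\ge1$ and $D\ge(2^{12}w)^{32}$, and fix a list of at most $M$ tests that are $(w,s)$-local.
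Suppose that the bits of $(h,\mu)$ are $K$-wise independent, where $K\ge C_0(s+\tau(w+\log M))^2$.
With probability at least $1-2^{1-\tau}$, every branch of the canonical tree queries fewer than $\tau$ units.
\end{lemma}

The usual encoding argument does not apply directly.
To change the value of a unit, a decoder must learn the positions of its neighbors, and it then gains nothing from locating those neighbors later.
We avoid this by decoding only some of the steps.

\begin{proof}
First suppose that $(h,\mu)$ is uniform.
A \emph{$q$-path} is a path from the root to the end of a step that queries exactly $q$ units in total.
We claim that
\begin{equation}\label{eq:qpath}
\Pr[\text{there is a $q$-path}]\le(256w)^qD^{-q/32}.
\end{equation}

\emph{Selecting steps.}
Consider a $q$-path with tests $T_1,T_2,\dots$, queried sets $Q_1,Q_2,\dots$, and answers $\pi$.
Let $\pi_{<j}$ denote the answers before step $j$.
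Since $T_j$ was possible, there are values $\sigma_j$ on $Q_j$ that, together with $\pi_{<j}$, make it true.
No earlier test in the list was possible, so
\begin{equation}\label{eq:first}
\text{$T_j$ is the first test that holds at $m(\xi)$, for every $\xi$ extending $\pi_{<j}$ and $\sigma_j$.}
\end{equation}
Given a set $I$ of steps, call $U\in Q_j$ \emph{fresh} if $j\in I$ and there is no $j'\in I$ with $j'<j$ such that $U\in N(U')$ for some $U'\in Q_{j'}$.
Every unit has at most two neighbors.
Hence at least $q/2$ of the queried units lie in $N(U')$ for at most three queried units $U'$.
For a uniformly random $I$, each of these is fresh with probability at least $1/16$.
Fix $I$ with at least $q/32$ fresh units.
Let $\xi^*$ equal $\sigma_j$ on $Q_j$ for $j\in I$, and equal $\pi$ on $Q_j$ for $j\notin I$.

\emph{The decoder.}
The decoder receives a vector $z\in\bF_2^{\mathrm{cells}}$ and an advice string, and it may probe entries of $h$.
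The advice is a list of at most $q$ items, divided into groups.
An item consists of an index in $[w]$, an old value, and a new value.
With one further bit per item to mark the ends of groups, there are at most $(64w)^q$ advice strings.
For each group, the decoder does the following, aborting if an instruction cannot be carried out.
\begin{enumerate}
\item It finds the first test that holds at $z$. The indices select blocks read by this test.
\item For each selected block $B$, it probes $h(U(B))$ and aborts unless this is the label of $B$. A successful check of a unit not probed before is a \emph{hit}.
\item It then probes the neighbors of the owners of the selected blocks. For each selected $B$, it adds to $z$ the two vectors $\Phi_B$ given by the old and the new value.
\end{enumerate}
Fix $z$ and the advice, and let $h$ be uniform.
A check of an unprobed unit succeeds with probability $1/D$, conditionally on the past.
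So the decoder scores at least $q/32$ hits with probability at most $D^{-q/32}$.

Now draw $\xi$ uniformly and independently of $(h,\mu)$, and put $z=m(\xi)$.
Since $\mu$ is uniform, $z$ is independent of $h$.
The probability that some advice yields at least $q/32$ hits is therefore at most $(64w)^qD^{-q/32}$.

On the other hand, suppose that $(h,\mu)$ has a $q$-path, and choose $I$ and $\xi^*$ as above.
With probability $4^{-q}$, the values $\xi$ extend $\xi^*$.
In that case, give one group for each $j\in I$, in increasing order.
The group lists the live blocks of the units in $Q_j$, with old values $\sigma_j$ and new values $\pi$.
By induction, the decoder begins this group with a vector $m(\xi')$ where $\xi'$ extends $\pi_{<j}$ and $\sigma_j$.
Indeed, earlier steps in $I$ have been changed to $\pi$, and the other steps agreed with $\pi$ from the start.
By~\eqref{eq:first}, the decoder finds $T_j$.
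All its checks succeed, and each fresh unit gives a hit.
This proves~\eqref{eq:qpath}.

Call a path \emph{long} if it ends with the first step at which the number of queried units reaches or exceeds $\tau$.
A tree has at most $4^q$ different $q$-paths.
So the expected number of long paths is at most
\begin{equation}\label{eq:long}
\sum_{q\ge\tau}\big(2^{10}wD^{-1/32}\big)^q\le\sum_{q\ge\tau}4^{-q}\le2^{-\tau}.
\end{equation}

\emph{Limited independence.}
The \emph{transcript} of a long path records, for each step, the test, the live blocks read by it whose owners are queried in that step, and the answers.
There are at most $\tau$ steps, so there are at most $(2M5^w)^\tau$ transcripts.
A given transcript occurs exactly when, at each step, all tests preceding the recorded one are impossible, the recorded test is possible, and the recorded blocks are exactly its live blocks with unqueried owners.
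This is a conjunction of at most $\tau M$ conditions, each concerning one test and thus depending on at most $s$ bits.
It is therefore a CNF with at most $\tau M2^s$ clauses.
Apply Theorem~\ref{thm:bazzi} with $\delta=2^{-\tau}(2M5^w)^{-\tau}$ and sum over transcripts.
By~\eqref{eq:long}, the expected number of long paths under $K$-wise independence is at most $2^{1-\tau}$.
\end{proof}

\section{A Self-Reduction of the Weak Rank Principle}\label{sec:step}

The next proposition is the main step.
We call $\WR_r(\A)$ the outer formula and $\WR_{2^\eta}(\A)$ the inner formula, and write $\sX',\sY',\sZ'$ for the inner variables.

\begin{proposition}\label{prop:step}
There is an absolute constant $C_1$ with the following property.
Let $t\ge2$, $1\le\eta\le t$, $1\le k<2^t$, $n\le2^t$, and $\log r\ge C_1\eta\log^2(kt)$.
Let $\A\in\bF_2^{n\times n}$.
Consider at most $2^t$ DNFs in the outer variables, each of width at most $k$ and with at most $2^{t+k}$ terms.
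Then there is a substitution $\rho$ such that:
\begin{enumerate}
\item[(i)] Each outer variable becomes a Boolean function of at most $12t$ inner variables.
\item[(ii)] Each outer axiom becomes a consequence of at most two inner axioms.
\item[(iii)] Each given DNF has a decision tree of depth at most $24kt$ in the inner variables, with two properties.
For every $0$-branch $\alpha$ and every term $\beta$ of the DNF, $\alpha\wedge\beta^\rho$ is $2k$-refutable.
For every $1$-branch $\alpha$, there is a term $\beta$ such that $\alpha\wedge\neg\beta^\rho$ is $2k$-refutable.
\end{enumerate}
\end{proposition}

The proof occupies the rest of this section.
Put $w=k(\eta+3)$, and let $D$ be the least power of two that is at least $(2^{12}w)^{32}$.
Put $s=4wD^2$, $\tau=4t$, and $M=2^{t+k}$.
Let $K$ be the least integer allowed by Lemma~\ref{lem:switch}, and define $\varphi$ by~\eqref{eq:phi}.
Both $D$ and $K$ are $(kt)^{O(1)}$.
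Throughout, $a=(i,j)$ ranges over $[n]^2$.

\subsection{The Masked System}

Let $\calV$ be the complete binary tree whose leaves are the inner columns $1,\dots,2^\eta$, in order.
If the leaves below $v\in\calV$ are $p+1,\dots,p'$, put
\[
\val(a,v):=\sZ'_{a,p'}+\sZ'_{a,p}.
\]
For a node $v$ with children $v_0,v_1$, we have $\val(a,v)=\val(a,v_0)+\val(a,v_1)$ identically.

Define a larger ordered tree $\calT$ with root $*$.
The root has $D$ children, labeled by $[D]$, whose \emph{type} is the root of $\calV$.
If $v$ is internal, a node of type $v$ has $D$ children of type $v_0$ and $D$ children of type $v_1$, each group labeled by $[D]$.
If $\kappa$ is a leaf of $\calV$, a node of type $\kappa$ has $D^2$ \emph{terminal} children, labeled by $(\kappa,b,b')$ for $b,b'\in[D]$.
The root and the terminal nodes have no type.
Write $\ch(\omega)$ for the set of children of $\omega$.

The units are $(a,v)$ for $v\in\calV$, and $(\sX,i,\kappa)$ and $(\sY,j,\kappa)$ for leaves $\kappa$.
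The cells are $(a,\omega)$ for $\omega\ne*$, and $(\sX,i,\kappa,b)$ and $(\sY,j,\kappa,b)$ for $b\in[D]$.
Choose the positions and masks as follows, using independent uniformly random linear forms.
\begin{itemize}
\item For each $v$, each bit of $h(a,v)$ is the value of a linear form at $\varphi(i)\otimes\varphi(j)$. So is $\mu(a,\omega)$, for each $\omega\ne*$. These forms do not depend on $a$.
\item For each $\kappa,b$, the mask $\mu(\sX,i,\kappa,b)$ is the value of a linear form at $\varphi(i)$, and $\mu(\sY,j,\kappa,b)$ is the value of a linear form at $\varphi(j)$. These forms do not depend on $i$ or $j$.
\item The positions $h(\sX,i,\kappa)$ and $h(\sY,j,\kappa)$ are uniform and independent of everything else.
\end{itemize}
The bits of $(h,\mu)$ are then $K$-wise independent.

A typed node is \emph{active for $a$} if its label is $h(a,v)$, where $v$ is its type, and its parent is either $*$ or active for $a$.
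A terminal node with label $(\kappa,b,b')$ is active for $a$ if its parent is active, $b=h(\sX,i,\kappa)$, and $b'=h(\sY,j,\kappa)$.
The contents of the cells are the following functions of the inner variables:
\begin{align*}
x_{i,\kappa,b}&:=\mu(\sX,i,\kappa,b)+\one{b=h(\sX,i,\kappa)}\,\sX'_{i,\kappa},\\
y_{j,\kappa,b}&:=\mu(\sY,j,\kappa,b)+\one{b=h(\sY,j,\kappa)}\,\sY'_{j,\kappa},\\
m(a,\omega)&:=\mu(a,\omega)+\one{\omega\text{ is active for }a}\cdot
\begin{cases}
\A_a&\text{if }\omega\in\ch(*),\\
\val(a,v)&\text{if $\omega\notin\ch(*)$ has type }v,\\
\val(a,\kappa)&\text{if $\omega$ is terminal with label }(\kappa,b,b').
\end{cases}
\end{align*}
We also set $\mu(a,*)=0$ and $m(a,*)=\A_a$.

We check that this is a masked system.
For $\omega$ of type $v$, the cells $(a,\omega')$ with $\omega'\in\ch(\omega)$ form a block.
It has owner $(a,v)$, it has the label of $\omega$, and it is live when $\omega$ is active for $a$.
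For internal $v$, the unit $(a,v)$ has neighbors $(a,v_0),(a,v_1)$ and value $(\val(a,v_0),\val(a,v_1))$.
For a leaf $\kappa$, the unit $(a,\kappa)$ has neighbors $(\sX,i,\kappa),(\sY,j,\kappa)$ and value $\val(a,\kappa)$.
The cell $(\sX,i,\kappa,b)$ is a block by itself, with label $b$, and it is live when $b=h(\sX,i,\kappa)$.
Its owner $(\sX,i,\kappa)$ has no neighbors and has value $\sX'_{i,\kappa}$.
The same applies to $\sY$.
One-bit values are padded with a zero, which $\Phi_B$ ignores.
The cells of the children of $*$ lie in no block and are accounted for by $\Phi_0$.
The contents now have the form~\eqref{eq:contents}, and the value of each unit is determined by at most three inner variables.

\subsection{The Substitution}

Each node of $\calT$ will contribute a summand $g(a,\omega)$ to the outer sum for $a$.
For a nonterminal node, put
\[
g(a,\omega):=\mu(a,\omega)+\sum_{\omega'\in\ch(\omega)}\mu(a,\omega').
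\]
For a terminal node with parent $\hat\omega$ and label $(\kappa,b,b')$, put
\[
g(a,\omega):=\mu(a,\omega)+\one{\hat\omega\text{ is active for }a}
\big(x_{i,\kappa,b}+\mu(\sX,i,\kappa,b)\big)\big(y_{j,\kappa,b'}+\mu(\sY,j,\kappa,b')\big).
\]
For each $a$ and $\omega$, the equation
\begin{equation}\label{eq:telescope}
g(a,\omega)=m(a,\omega)+\sum_{\omega'\in\ch(\omega)}m(a,\omega')
\end{equation}
follows from at most two inner axioms.
At the active child of $*$, it says that $\sZ'_{a,2^\eta}+\sZ'_{a,0}=\A_a$.
At an active terminal node, it says that $\val(a,\kappa)=\sX'_{i,\kappa}\sY'_{j,\kappa}$.
At every other node it holds identically.

Next we write the summands as inner products.
Let $\Psi$ be the set of monomials of degree at most $\Lambda=(\eta+1)\log D+1$ in $tK$ variables.
The indicator that $\hat\omega$ is active is a product of $(\eta+1)\log D$ affine functions of $\varphi(i)\otimes\varphi(j)$.
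Expanding, we obtain
\begin{equation}\label{eq:expand}
g(a,\omega)=\sum_{\nu,\nu'\in\{0,1\}}\ \sum_{\psi,\psi'\in\Psi}
\gamma(\omega,\nu,\nu',\psi,\psi')\,
\psi(\varphi(i))\,x_{i,\kappa,b}^{\nu}\cdot\psi'(\varphi(j))\,y_{j,\kappa,b'}^{\nu'} .
\end{equation}
For nonterminal $\omega$, only $\nu=\nu'=0$ occurs and the factors $x,y$ are absent.
The coefficients $\gamma$ depend on the random linear forms but not on $a$.

Split each coefficient, independently and uniformly at random, into shares $\gamma=\gamma_1+\dots+\gamma_{k+1}$.
Create an outer column $p=(\omega,u,\nu,\nu',\psi,\psi')$ for each term of~\eqref{eq:expand}, including terms with zero coefficient, and each $u\in[k+1]$.
We call $u$ the \emph{color} of this column and of its variables.
Substitute
\[
\sX_{i,p}\mapsto\gamma_u(\omega,\nu,\nu',\psi,\psi')\,\psi(\varphi(i))\,x_{i,\kappa,b}^{\nu},
\qquad
\sY_{j,p}\mapsto\psi'(\varphi(j))\,y_{j,\kappa,b'}^{\nu'}.
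\]
The products $\sX^\rho_{i,p}\sY^\rho_{j,p}$ over the columns of $\omega$ sum to $g(a,\omega)$.

Order the columns first by the postorder of $\calT$, then by color, and then in any fixed way.
This arrangement does not depend on the random choices.
Let $\done(\omega)$ consist of the children of $\omega$ and the earlier siblings of $\omega$ and of its ancestors.
These are the roots of the maximal subtrees completed before $\omega$.
Substitute $\sZ_{a,0}\mapsto0$, and for a column $p$ of $\omega$ substitute
\begin{equation}\label{eq:left}
\sZ_{a,p}\mapsto\sum_{\omega'\in\done(\omega)}m(a,\omega')+\sum_{p'\le p\text{ in }\omega}\sX^\rho_{i,p'}\sY^\rho_{j,p'} .
\end{equation}
At the last column of $*$, this equals $\A_a$ identically, by~\eqref{eq:telescope}.

The number of columns is at most $4(k+1)|\calT||\Psi|^2$.
Since $|\calT|=D^{O(\eta)}$ and $|\Psi|\le(tK+1)^\Lambda$, its logarithm is $O(\eta\log^2(kt))$.
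So there are at most $r$ columns if $C_1$ is large.
In the remaining columns, placed last, substitute $0$ for $\sX,\sY$ and $\A_a$ for $\sZ_{a,p}$.
These columns have no color.

Every cell in~\eqref{eq:left} belongs to a child of $\omega$ or of an ancestor of $\omega$, or is one of the two cells with contents $x_{i,\kappa,b}$ and $y_{j,\kappa,b'}$.
Call all cells of these kinds the \emph{scope} of $\sZ_{a,p}$.
The scope of $\sX_{i,p}$ or $\sY_{j,p}$ is the at most one cell in its image.
A scope meets at most $\eta+3$ blocks, so each image depends on at most $3(\eta+3)\le12t$ inner variables.
This proves~(i).

For~(ii), the only outer axioms that may not hold identically are those at the first column of a node $\omega^+$ that follows a node $\omega$ in postorder.
Here $\done(\omega^+)=(\done(\omega)\setminus\ch(\omega))\cup\{\omega\}$.
The axiom therefore becomes exactly~\eqref{eq:telescope}.

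\subsection{The Decision Trees}

For a column $p$ of $\omega$, equation~\eqref{eq:telescope} shows that the expression~\eqref{eq:left} equals
\begin{equation}\label{eq:right}
\sum_{\omega'\in\done(\omega)\setminus\ch(\omega)}m(a,\omega')+m(a,\omega)+\sum_{p'>p\text{ in }\omega}\sX^\rho_{i,p'}\sY^\rho_{j,p'}
\end{equation}
whenever at most two particular inner axioms hold.
This second expression also uses only cells in the scope of $\sZ_{a,p}$.

Consider a term $\beta$ of one of the given DNFs.
It has at most $k$ variables, so we may assign to it a color $u$ that none of them has.
This assignment does not depend on the random choices.
Replace the variables $\sX_{i,p}$ and $\sY_{j,p}$ of $\beta$, and those without a color, by their images.
Replace $\sZ_{a,p}$ by~\eqref{eq:left} if its color is less than $u$, and by~\eqref{eq:right} if its color is greater than $u$.
Regarded as a function of the contents of the cells, the result is a test $T_\beta$ with three properties.
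\begin{enumerate}
\item[(a)] It agrees with $\beta^\rho$ on all assignments that satisfy a certain set of at most $2k$ inner axioms.
\item[(b)] Its definition involves no random data other than shares of colors different from $u$.
\item[(c)] It is $(w,s)$-local.
\end{enumerate}
Properties (a) and (b) hold by construction.
For (c), a scope has at most $(\eta+3)D^2$ cells, each with one mask bit.
Which of its blocks are live, and how its contents depend on $\xi$, are determined by these bits and by the positions of at most $3(\eta+3)$ units.
Those units are the owners of its blocks, which include the units of all typed ancestors, and their neighbors.
The test thus depends on at most $w(D^2+3\log D)\le s$ bits.

Fix a DNF and a color $u$.
The shares of the other colors are jointly uniform and independent of $(h,\mu)$.
Condition on them.
By~(b), the tests assigned to $u$ form a fixed list, and the bits of $(h,\mu)$ are still $K$-wise independent.
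By Lemma~\ref{lem:switch}, the canonical tree of this list queries fewer than $4t$ units on every branch, except with probability $2^{1-4t}$.
There are at most $2^t(k+1)\le2^{2t}$ pairs of a DNF and a color.
So some outcome of the random choices is good for all of them, and we fix it.

For each DNF, run its $k+1$ canonical trees in turn and output the disjunction of their outputs.
Implement a query to a unit by at most three queries to inner variables.
The depth is at most $3(k+1)\cdot4t\le24kt$.
A $0$-branch makes every $T_\beta$ false, and a $1$-branch makes one particular $T_\beta$ true.
Together with~(a), this proves~(iii) and completes the proof of Proposition~\ref{prop:step}.\qed

\section{From Size to Degree: Proof of Theorem~\ref{thm:lift}}

Constants in this section may depend on $c$ and $d$.
Fix a refutation of size $S\le2^{t/3}$, and discard the clauses and variables of $\calF$ that it does not use.
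The reduction now involves at most $cS$ variables and $cS$ axioms of $\WR_r(\A)$.
These mention at most $4cS\le2^t$ indices in $[n]$.
Let $\A'$ be the principal submatrix on those indices.

Identify a monomial with its set of literals.
Let $\calM_0$ consist of the monomials of the refutation, the single literals, and the empty monomial.
Let $\calM$ consist of all unions of two members of $\calM_0$.
For each $W\in\calM$, add a definition
\[
e_W:=\bigvee_{l\in W}\bar l .
\]
The enlarged extension has depth at most $d+1$, and it has $O(S^2)\le2^t$ literals.

\subsection{Assigning Decision Trees}

\begin{lemma}\label{lem:eval}
Put $k=c(24t)^{d+1}$.
We can assign to each literal $l$ a decision tree $\Gamma_l$ of depth at most $k$ in the variables of $\WR_{2^\eta}(\A')$, with $\Gamma_{\bar l}$ obtained by negating the outputs of $\Gamma_l$, so that:
\begin{enumerate}
\item[(E1)] For each definition $e:=\bigvee_i l_i$ and each $i$, the conjunction of any $0$-branch of $\Gamma_e$ with any $1$-branch of $\Gamma_{l_i}$ is $k$-refutable.
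\item[(E2)] For each such definition and each $1$-branch $\alpha$ of $\Gamma_e$, there is an $i$ such that the conjunction of $\alpha$ with any $0$-branch of $\Gamma_{l_i}$ is $k$-refutable.
\item[(E3)] For each clause of $\calF$, any conjunction of $0$-branches, one from the tree of each of its literals, is $k$-refutable.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $k_j=c(24t)^j$.
Set $\eta_{d+1}=\eta$ and $\eta_j=\lceil C_1\eta_{j+1}\log^2(k_jt)\rceil$ for $0\le j\le d$.
Then $\eta_j=O(\eta(\log t)^{2d+2})$.
If $C$ is large, we have $\eta_0\le\log r$, and $\eta_j\le t$ and $k_j<2^t$ for all $j$.
Put $r_0=r$ and $r_j=2^{\eta_j}$ for $j\ge1$.

By induction on $j$, we assign trees in the variables of $\WR_{r_j}(\A')$ to all literals of depth at most $j$, satisfying the conclusions with $k_j$ in place of $k$.
For $j=0$, the trees compute the functions in the $c$-reduction.

Given the trees for $j\le d$, consider each definition $e:=\bigvee_il_i$ of depth $j+1$.
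Form the DNF whose terms are the $1$-branches of all the $\Gamma_{l_i}$.
It has width at most $k_j$ and at most $2^{t+k_j}$ terms.
Apply Proposition~\ref{prop:step} to these DNFs, and let $\Gamma_e$ be the tree given by~(iii).
In each old tree, replace a query by queries to the at most $12t$ variables on which its image depends.
All trees now have depth at most $k_{j+1}$.

Each branch of a modified tree implies the image of a branch of the old tree with the same output.
By~(ii), the conditions established earlier persist, with $2k_j\le k_{j+1}$ axioms.
For a new definition, (E1) follows from the first property in~(iii).
For (E2), let $\beta$ be the term that~(iii) associates with $\alpha$, and choose $i$ so that $\beta$ is a $1$-branch of the old $\Gamma_{l_i}$.
Every $0$-branch of the modified $\Gamma_{l_i}$ implies $\neg\beta^\rho$, as required.
\end{proof}

\subsection{Translating the Refutation}

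We now work with polynomials in the variables of $\WR_{2^\eta}(\A')$, over the field of the refutation, writing $1-x$ for $\bar x$.
Write $f\equiv g$ if $f-g$ is a sum of multiples of polynomial axioms of this formula, each multiple having degree $O(k)$.
Each argument below multiplies such relations by only a bounded number of polynomials of degree $O(k)$, so one constant suffices throughout.

Identify a branch with the product of its literals.
If a conjunction $\alpha$ of $O(k)$ literals is $k$-refutable, then $\alpha\equiv0$.
Indeed, $\alpha$ and the relevant axioms involve $O(k)$ variables.
Modulo the Boolean axioms, $\alpha$ is a sum of indicators of assignments to these variables, and each such assignment falsifies a clause.

Let $P_l$ be the sum of the $1$-branches of $\Gamma_l$.
Then $\deg P_l\le k$, $P_l+P_{\bar l}=1$, and $P_lP_{\bar l}\equiv0$.
For $W\in\calM$, put $H_W:=1-P_{e_W}$.

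\begin{lemma}\label{lem:hom}
We have $H_\emptyset\equiv1$ and $H_{\{l\}}\equiv P_l$.
For $W,W'\in\calM_0$, we have $H_{W\cup W'}\equiv H_WH_{W'}$.
If $W\in\calM_0$ is the polynomial axiom of a clause of $\calF$ or of its extension, then $H_W\equiv0$.
\end{lemma}

\begin{proof}
Consider a definition $e:=\bigvee_il_i$ and a polynomial $G$ of degree $O(k)$.
Summing (E1) over branches gives $P_{\bar e}P_{l_i}\equiv0$.
We also have
\begin{equation}\label{eq:or}
GP_{l_i}\equiv0\text{ for all }i\quad\Longrightarrow\quad GP_e\equiv0 .
\end{equation}
To see this, take a $1$-branch $\alpha$ of $\Gamma_e$ and the index $i$ from (E2).
Then $\alpha P_{\bar l_i}\equiv0$, so $G\alpha=G\alpha P_{l_i}+G\alpha P_{\bar l_i}\equiv0$.
Applied to $e_W$, these two facts give
\begin{gather}
H_W\equiv H_WP_l\quad\text{for all }l\in W,\label{eq:and1}\\
G\equiv GP_l\text{ for all }l\in W\quad\Longrightarrow\quad G\equiv GH_W.\label{eq:and2}
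\end{gather}

Taking $G=1$ and $W=\emptyset$ gives $H_\emptyset\equiv1$.
Taking $G=P_l$ gives $P_l\equiv P_lH_{\{l\}}\equiv H_{\{l\}}$.
Taking first $G=H_WH_{W'}$ and then $G=H_{W\cup W'}$ gives
\[
H_WH_{W'}\equiv H_WH_{W'}H_{W\cup W'}\equiv H_{W\cup W'}.
\]

If $W$ comes from a clause of $\calF$ or from a clause $\bar l_i\vee e$, then $|W|\le c$.
In this case $H_W\equiv H_W\prod_{l\in W}P_l\equiv0$, by~\eqref{eq:and1} and by (E3) or (E1).
The remaining case is $W=\{e,\bar l_1,\dots,\bar l_s\}$.
Here~\eqref{eq:and1} gives $H_WP_{l_i}\equiv0$ for all $i$, and then~\eqref{eq:or} gives $H_W\equiv H_WP_e\equiv0$.
\end{proof}

Extend $W\mapsto H_W$ to a linear map $H$ on polynomials whose monomials lie in $\calM$.
Its values have degree at most $k$.
By Lemma~\ref{lem:hom}, $H(f)\equiv0$ for every polynomial axiom $f$ used in the refutation, and $H(fg)\equiv H(f)H(g)$ whenever the monomials of $f$ and $g$ lie in $\calM_0$.

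Applying $H$ to an SoS refutation gives
\[
-1\equiv\sum_jH(q_j)^2,
\]
which is an SoS refutation of $\WR_{2^\eta}(\A')$ of degree $O(k)$.

For a PC refutation, we derive $H(f)$ for each line $f$ in turn.
Axioms and linear combinations are immediate, and a multiplication step uses $H(lf)\equiv P_lH(f)$.
Since every $H(f)$ has degree at most $k$, the degree stays $O(k)$ throughout.
The last line gives $H(1)\equiv1$.
As $k=O(t^{d+1})$, this proves Theorem~\ref{thm:lift}.\qed

\section{Degree Lower Bounds: Proofs of Proposition~\ref{prop:degree} and Theorem~\ref{thm:main}}

\subsection{Polynomial Calculus}

We use the reduction from the pigeonhole principle~\cite{SU04,GGPS23} and the following theorem.

\begin{theorem}[Razborov~\cite{Raz98}]\label{thm:php}
Let $n>r$, and let $\mathsf P_{j,p}$ be Boolean variables for $j\in[n]$ and $p\in[r]$.
Over any field, every PC refutation of
\[
\sum_p\mathsf P_{j,p}=1,\qquad
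\mathsf P_{j,p}\mathsf P_{j',p}=0\ \ (j\ne j'),\qquad
\mathsf P_{j,p}\mathsf P_{j,p'}=0\ \ (p\ne p')
\]
has degree at least $r/2+1$.
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{prop:degree} for PC]
If $n\le r$, the formula is satisfiable.
Otherwise, regard the entries of $\A$ as $0$ and $1$ in the given field and make the linear substitution
\[
\sX_{i,p}\mapsto\sum_{j}\A_{i,j}\mathsf P_{j,p},\qquad
\sY_{j,p}\mapsto\mathsf P_{j,p},\qquad
\sZ_{i,j,p}\mapsto\A_{i,j}\sum_{p'\le p}\mathsf P_{j,p'} .
\]
In degree two, the pigeonhole equations imply that all these images are Boolean, that $\sZ_{i,j,p}-\sZ_{i,j,p-1}=\sX_{i,p}\sY_{j,p}$, and that $\sZ_{i,j,r}=\A_{i,j}$.
In every characteristic, a Boolean solution of these equations also satisfies them modulo $2$.
Each clause has at most four variables, so its image has a derivation of constant degree.
A degree-$\Delta$ refutation would therefore contradict Theorem~\ref{thm:php}, since $\Delta<r/2$.
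\end{proof}

\subsection{Sum-of-Squares}

We restrict to a linear system and use Grigoriev's pseudoexpectation for parity constraints~\cite{Gri01}.

\begin{proof}[Proof of Proposition~\ref{prop:degree} for SoS]
Define $\varphi$ by~\eqref{eq:phi} with $K=3\Delta$.
Form $\Delta+1$ consecutive groups of columns, each indexed by pairs $(b,b')\in[3\Delta t]^2$.
For each such column $p$, take a new variable $\zeta_p\in\bF_2$ and substitute
\[
\sX_{i,p}\mapsto\zeta_p\,\varphi(i)_b,\qquad \sY_{j,p}\mapsto\varphi(j)_{b'}.
\]
Set $\sX$ and $\sY$ to zero in all other columns, and replace each $\sZ_{a,p}$ by the true partial sum.
Every variable is now an affine function of $\zeta$ over $\bF_2$.
All axioms hold identically except those stating that $G_a(\zeta)=\A_a$, where the linear form $G_a$ has coefficient vector $\varphi(i)\otimes\varphi(j)$ on each group.

For $J\subseteq[n]^2$, put $G_J=\sum_{a\in J}G_a$ and $\A_J=\sum_{a\in J}\A_a$.
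Let $\calL_q$ be the set of sums of the linear parts of at most $q$ variables.
A real polynomial of degree $q$ becomes a linear combination of the characters $\chi_\lambda=(-1)^{\lambda(\zeta)}$ with $\lambda\in\calL_q$.
We claim that
\begin{equation}\label{eq:expansion}
G_J\in\calL_\Delta\text{ and }|J|\le2\Delta\quad\Longrightarrow\quad|J|\le\Delta .
\end{equation}
Write $G_J$ as a sum of the linear parts of at most $\Delta$ variables.
Some group contains none of their columns.
On that group, each of these linear parts is zero or agrees with some $G_a$.
Hence $G_J$ agrees there with $G_I$ for some $I$ with $|I|\le\Delta$.
Any $3\Delta$ of the vectors $\varphi(i)\otimes\varphi(j)$ are independent, so $J=I$.

Define a linear functional by $\pE[\chi_\lambda]=(-1)^{\A_J}$ if $\lambda=G_J$ with $|J|\le\Delta$, and $\pE[\chi_\lambda]=0$ otherwise.
Such a $J$ is unique, and $\pE[1]=1$.
For $\lambda\in\calL_{\Delta-1}$, both $\lambda$ and $\lambda+G_a$ lie in $\calL_\Delta$.
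So~\eqref{eq:expansion} gives $\pE[\chi_{\lambda+G_a}]=(-1)^{\A_a}\pE[\chi_\lambda]$.
Thus $\pE$ vanishes on every multiple of an axiom that has degree at most $\Delta$.

For $\lambda,\lambda'\in\calL_{\lfloor\Delta/2\rfloor}$, write $\lambda\sim\lambda'$ if $\pE[\chi_{\lambda+\lambda'}]\ne0$.
By~\eqref{eq:expansion}, this is an equivalence relation.
Within a class with representative $\lambda_0$, we have $\pE[\chi_{\lambda+\lambda'}]=\pE[\chi_{\lambda+\lambda_0}]\,\pE[\chi_{\lambda'+\lambda_0}]$.
The moment matrix is therefore block diagonal, with positive semidefinite blocks of rank one.
So $\pE$ is nonnegative on squares of degree at most $\Delta$, and applying it to a refutation would give $-1\ge0$.
\end{proof}

\subsection{The Size Lower Bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The formula $\WR_r(\A)$ is $4$-reducible to itself, so it suffices to treat a CNF that is $c$-reducible to it.
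Let $C$ be the constant of Theorem~\ref{thm:lift}.
For a small constant $\varepsilon'>0$, put
\[
t=\Big\lfloor2^{\varepsilon'(\log r)^{1/(2d+3)}}\Big\rfloor,\qquad
\Delta=\lceil Ct^{d+1}\rceil,\qquad
\eta=\big\lceil\log\big((\Delta+1)(3\Delta t)^2\big)\big\rceil .
\]
Then $\eta=O(\log t)$.
For small $\varepsilon'$ and large $r$, we have $t\ge C$, $\eta\le\sqrt t$, and $C\eta(\log t)^{2d+2}\le\log r$.
By Theorem~\ref{thm:lift}, a depth-$d$ SoS or PC refutation of size at most $2^{t/3}$ would give a degree-$\Delta$ refutation of $\WR_{2^\eta}(\A')$.
This contradicts Proposition~\ref{prop:degree}.
By Remark~\ref{rem:frege}, depth-$d$ Frege refutations have size $2^{\Omega(t)}$ as well.
The theorem follows with $\varepsilon=\varepsilon'/2$.
\end{proof}

\section{Proofs for Lower Bound Applications}

In each case we give a local reduction and apply Theorem~\ref{thm:main}.
Unused columns are placed last and filled with zeros.

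\subsection{The Oddtown Principle: Proof of Corollary~\ref{cor:odd}}

Let $\A_{i,j}=\one{i<j}$.
Take row $i$ of the Oddtown matrix to be a $1$, followed by the triples $(\sX_{i,p},\sY_{i,p},\sX_{i,p}+\sY_{i,p})$ for $p\in[r]$.
Over $\bF_2$, the $p$th triples of rows $i$ and $j$ have inner product $\sX_{i,p}\sY_{j,p}+\sX_{j,p}\sY_{i,p}$.
Substitute $0$ for the empty partial sum, and $1+\sZ_{i,j,p}+\sZ_{j,i,p}$ for the partial sum after the first column and $p$ triples.
Inside a triple, add the relevant products to the preceding expression.
The final sum is $1+\A_{i,j}+\A_{j,i}=\one{i=j}$.
Each image depends on at most six variables, and each clause follows from at most two axioms of $\WR_r(\A)$.\qed

\subsection{Matrix Rigidity: Proof of Corollary~\ref{cor:rigid}}

As in~\cite{KY26}, set $\mathsf E=0$.
Give the fresh variables constant values that satisfy the sparsity clauses.
What remains is $\WR_r(\A)$.\qed

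\subsection{Tensor Rank: Proof of Corollary~\ref{cor:tensor}}

Let $\A_{(i,\ell),j}=\bm T_{i,j,\ell}$, padded with zero columns to form a square matrix.
Index the first $nr$ summands by $(\ell',p)\in[n]\times[r]$ in lexicographic order, and substitute
\[
\mathsf U_{i,(\ell',p)}\mapsto\sX_{(i,\ell'),p},\qquad
\mathsf V_{j,(\ell',p)}\mapsto\sY_{j,p},\qquad
\mathsf W_{\ell,(\ell',p)}\mapsto\one{\ell=\ell'} .
\]
For the entry $(i,j,\ell)$, replace the partial sums by $0$ before the group $\ell'=\ell$, by $\sZ_{(i,\ell),j,p}$ within that group, and by $\bm T_{i,j,\ell}$ after it.
Each clause then follows from at most two axioms of $\WR_r(\A)$.
For the last assertion, take $r=\lfloor n^\delta\rfloor$.\qed

\end{document}
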